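\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Renormalization and naked singularities for the Einstein--Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

We construct naked singularities for the Einstein--Euler system
\begin{equation}\label{ee}
\mathrm{Ric}-\tfrac12 R\,g=(\rho+p)\,\xi\otimes\xi+p\,g,\qquad p=K\rho,
\end{equation}
in $3+1$ dimensions, for every $0<K<1$. Here $\rho>0$ is the energy density, $\xi$ is the unit timelike velocity of the fluid, and $c=\sqrt K$ is the speed of sound. The value $K=\frac13$ describes radiation. We work in spherical symmetry, with the area radius $r$ and a retarded time $u$ as coordinates:
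\begin{equation}\label{bondi}
g=-e^{2\omega}(1-M)\,du^2-2e^{\omega}\,du\,dr+r^2g_{S^2},\qquad
\xi=e^{\zeta-\omega}\pr_u+v\,\pr_r .
\end{equation}
Throughout we write
\begin{gather*}
v=\tfrac12\big(e^{-\zeta}-(1-M)e^{\zeta}\big),\qquad
w=\tfrac12\big(e^{-\zeta}+(1-M)e^{\zeta}\big),\\
q=r^2\rho,\qquad k=\frac{K}{1+K},\qquad \gamma=1-2k=\frac{1-K}{1+K}.
\end{gather*}
In this symmetry class the Euler equations say that $\rho^{1-k}\xi$ is divergence free and that $\rho^k\xi^\flat$ is closed. Together with the two Einstein equations which contain no $u$ derivative, they read
\begin{equation}\label{sys}
\begin{aligned}
&\pr_u(r^2\rho^{1-k}e^\zeta)+\pr_r(r^2\rho^{1-k}e^\omega v)=0,\\
&\pr_u(\rho^ke^\zeta)-\pr_r(\rho^ke^\omega w)=0,\\
&r\pr_r\omega=\tfrac{1+K}2\,q\,e^{2\zeta},\\
&r\pr_rM=-M+\tfrac{1-K}2\,q+\tfrac{1+K}2\,q\,(1-M)e^{2\zeta}.
\end{aligned}
\end{equation}
If \eqref{sys} holds, then the difference of the two sides of \eqref{ee} has the form $-r^{-2}\mathcal C\,du^2+\mathcal E\,r^2g_{S^2}$, where
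\begin{equation}\label{con}
\mathcal C=e^\omega\big(r\pr_uM+(1+K)\,q\,e^\omega vw\big).
\end{equation}
This tensor is divergence free, which gives $\mathcal E=0$ and $\pr_r\mathcal C=0$. Hence a solution of \eqref{sys} solves \eqref{ee} as soon as $\mathcal C$ vanishes, or tends to zero, somewhere on each cone $u=\mathrm{const}$.

The system is invariant under the scaling
\[
(u,r,\rho,e^\omega)\mapsto(\lambda^\gamma u,\ \lambda r,\ \lambda^{-2}\rho,\ \lambda^{2k}e^\omega).
\]
Two static solutions will be used, both normalized by $\rho^ke^\omega w=1$. One is the regular \emph{star} $(\rho_0,M_0,\omega_0)$ with central density $1$. The other is the singular, scale invariant solution of Tolman \cite{T}, see also \cite{MZ}:
\begin{equation}\label{tolman}
q=M=q_*:=\frac{4K}{1+6K+K^2},\qquad v=0,\qquad
e^{\omega}=\frac{r^{2k}}{q_*^{k}\sqrt{1-q_*}} .
\end{equation}
As $\lambda\to0$, the rescaled stars converge to \eqref{tolman} away from the center.

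The weak cosmic censorship conjecture asserts that, generically, singularities which form from regular asymptotically flat data cannot be seen from far away; see \cite{C3}. Whether there are exceptions has to be decided for each matter model. Christodoulou found them for dust \cite{C1} and for a scalar field \cite{C2}, and Rodnianski, Shlapentokh-Rothman \cite{RS} found them in vacuum. In the last two cases the data have limited regularity. For \eqref{ee}, Ori and Piran \cite{OP} computed self-similar solutions which are naked for $K$ below about $0.01$. Guo, Had\v zi\'c and Jang \cite{GHJ} constructed these solutions rigorously, and made them asymptotically flat, when $K$ is sufficiently small. Theirs is the result closest to ours. For larger $K$, and in particular for radiation, simulations of critical collapse \cite{EC}, \cite{NC} point to the existence of naked singularities, but we know of no proof. Here we give one for all $0<K<1$. The mechanism is not self-similar: a star shrinks to a point at a rate which we prescribe.

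The idea comes from the work of Krieger, Schlag and Tataru on the critical Yang--Mills equation \cite{KST}, see also \cite{KST1}. They fix the scale $\lambda(t)$ of a concentrating stationary solution in advance and build the rest of the solution around it. Their corrections are integrated outward from $r=0$, as ordinary differential equations near the center and as wave equations further out. The remaining error is removed by means of its rapid decay. We make two changes to this plan. First, our scale is analytic before the blow up time and vanishes there to infinite order. Analyticity makes the inner corrections converge, and the infinite order of vanishing produces $C^\infty$ data. Second, we also remove the final error by evolving in $r$. Very dense stars are unstable in time \cite{HLR}, but in the radial direction they are stable, so no spectral theory is needed.

The other tools have known sources. Exchanging space and time in a one-dimensional hyperbolic system is a classical device of control theory \cite{Ci}. Solving away a flat error at a singular boundary is standard for Fuchsian equations \cite{Re}. The majorant in Section~\ref{sec:ren} goes back to Lax \cite{L}, see also \cite{W}. The Newtonian analogues of the star and of \eqref{tolman} were matched by Sandine \cite{S} in a construction of self-similar solutions to the Euler--Poisson system.

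\begin{theorem}\label{main}
Let $0<K<1$, $\beta>0$ and
\[
\lambda(u)=\exp(-|u|^{-\beta}).
\]
There exist smooth, spherically symmetric, complete and asymptotically flat Cauchy data for \eqref{ee} on $\R^3$ whose future development contains a region $\{-\tau\le u<0,\ r\ge0\}$ of the form \eqref{bondi}, with $M<1$, and has the following properties.

a) The central density is $\rho(u,0)=\lambda(u)^{-2}$, and it becomes infinite in finite proper time. In terms of the remaining proper time $s$,
\begin{equation}\label{rate}
\rho\sim C_{K,\beta}\,\big(s\,|\log s|^{1+\frac1\beta}\big)^{-1-\frac1K}.
\end{equation}
As $u\to0$ one has $(\lambda^2\rho,v,M)(u,\lambda y)\to(\rho_0,0,M_0)(y)$, locally uniformly in $y\ge0$.

b) The singularity is naked. Each cone $u=\mathrm{const}<0$ is future complete and reaches $r=\infty$. The ingoing radial null geodesics which leave the cone $u=-\tau$ at large radius, normalized against an affine generator of this cone, have uniformly bounded affine length in the maximal globally hyperbolic development.

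c) The solution extends smoothly across the Cauchy horizon $\{u=0,\ r>0\}$. For small $u>0$ the extension coincides with \eqref{tolman} in a region $0<C_0r^\gamma\le u$.
\end{theorem}

Asymptotic flatness means here that the induced metric is Euclidean up to $O(r^{-1})$, the second fundamental form is $O(r^{-2})$, the density is $O(r^{-4})$ and the velocity is bounded, with a gain of $r^{-1}$ for each derivative. Part b) is the incompleteness of future null infinity, which is the definition of a naked singularity in \cite{C3}, \cite{RS} and \cite{GHJ}.

The rates \eqref{rate} form a continuum, and all are faster than the self-similar rate $s^{-2}$. Thus the solutions differ from those of \cite{GHJ} also for small $K$. We make no claim of stability, so the theorem does not contradict the generic form of the conjecture. The stiff case $K=1$ is not covered, since then $\gamma=0$.

\section{The proof of the main theorem}\label{sec:proof}

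In this section we state three results, which treat the core of the star, the wave zone and the far field, and we deduce Theorem~\ref{main} from them.

We begin with the characteristic form of the Euler equations. Set
\[
R_\pm=\zeta\pm\kappa\log\rho,\qquad \kappa=\frac c{1+K}.
\]
Divide the first two equations in \eqref{sys} by $r\rho^{1-k}e^\omega$ and by $r^{-1}\rho^ke^\omega$ respectively, and add $\pm c$ times the first to the second. Using $dv=-w\,d\zeta+\frac12e^\zeta dM$ and $dw=-v\,d\zeta-\frac12e^\zeta dM$, one finds
\begin{equation}\label{char}
re^{-\omega}\pr_uR_\pm+\Lambda_\pm\,r\pr_rR_\pm=H_\pm,
\end{equation}
where
\begin{equation}\label{LH}
\begin{aligned}
\Lambda_\pm&=\frac{v\mp cw}{(1\pm c)e^\zeta}
=\frac12\Big(\frac{1\mp c}{1\pm c}\,e^{-2\zeta}-1+M\Big),\\
H_\pm&=\frac{(w\mp cv)\,r\pr_r\omega\mp2cv}{(1\pm c)e^{\zeta}}-\frac12\,r\pr_rM .
\end{aligned}
\end{equation}
By the last two equations in \eqref{sys}, $H_\pm$ are analytic functions of $(q,\zeta,M)$. We can always regard \eqref{char} as an evolution in $u$. When the flow is subsonic, $|v|<cw$, we can also regard \eqref{sys} as a diagonal hyperbolic system which evolves in $r$.

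Let $V\in\R^4$ be the difference between $(R_+,R_-,M,\omega)$ and its value on the solution \eqref{tolman}, and put $x=r^\gamma$. Then $q$, $\zeta$, $M$ and $re^{-\omega}/x$ are functions of $V$ alone. Hence for $|V|\le2\delta_0$, with $\delta_0$ small, \eqref{sys} takes the form
\begin{equation}\label{P}
\mathcal PV:=\pr_xV+\mathcal A(V)\pr_uV-x^{-1}G(V)=0 .
\end{equation}
Here $\mathcal A$ and $G$ are analytic, $\mathcal A$ is real and diagonal, and $G(0)=0$. We let $C_0$ be a bound for the entries of $\mathcal A$.

The first result provides the collapsing core. It is proved in Section~\ref{sec:ren}.

\begin{theorem}\label{inner}
There are $c_1,u_1>0$ and a smooth subsonic solution of \eqref{sys} with $M<1$ in the region
\[
\mathcal I=\{-u_1<u<0,\ \ 0\le x\le c_1|u|^{1+\beta}\}
\]
with the following properties.

a) As a function of $(u,r)$ it extends analytically across $r=0$, where
\begin{equation}\label{center}
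\rho=\lambda(u)^{-2},\qquad e^\omega=\lambda(u)^{2k},\qquad v=M=0 .
\end{equation}
No other analytic solution has these central values.

b) $(\lambda^2\rho,v,M)(u,\lambda y)\to(\rho_0,0,M_0)(y)$ locally uniformly as $u\to0$.

c) In the part of $\mathcal I$ where $x\ge\frac12c_1|u|^{1+\beta}$, the function $V$ and all its derivatives are $O(|u|^N)$ for every $N$.
\end{theorem}

We call a smooth function of $(u,x)$ \emph{flat} if $\sup_u|\pr_u^mf(u,x)|\le C_{m,N}\,x^N$ for all $m$ and $N$. The second result is proved in Section~\ref{sec:trans}.

\begin{theorem}\label{outer}
a) If $f$ is flat on $\R\times(0,x_1]$, then for some $x_0>0$ the equation $\mathcal PV=f$ has a flat solution on $\R\times(0,x_0]$ with $|V|\le\delta_0$.

b) Let $b$ be continuous on $[0,x_0]$, with $b(0)=0$ and $b'\ge C_0$ for $x>0$. In each of the two regions $\{\pm u\ge b(x)\}$ the equation $\mathcal PV=f$ has at most one flat solution with $|V|\le\delta_0$.
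\end{theorem}

The third result is proved in Section~\ref{sec:far}.

\begin{theorem}\label{far}
Suppose that a smooth solution of \eqref{ee} of the form \eqref{bondi}, with $M<1$ and $q<1$, is given near the segment $\{u=0,\ r_0/8\le r\le r_0\}$. Then for all small $\tau>0$ there is a smooth solution with $M<1$ in the strip
\[
\{-3\tau\le u\le\tau,\ \ r\ge r_0/4\}
\]
which agrees with the given one near $r=r_0/4$, and for which $\omega$, $M$, $r\pr_r\omega$ and $r\pr_rM$ are bounded.

Moreover, there are a radius $r_1$ and a new retarded time $\bar u(u)$, with $\bar u(-\tau)=0$, such that the solution extends to the wedge $\{r\ge r_1,\ -\frac32r\le\bar u\le0\}$. In the coordinates $(\bar u,r)$ it satisfies there
\begin{equation}\label{symb}
|\pr^\alpha M|+|\pr^\alpha\omega|\lesssim r^{-1-|\alpha|},\qquad
|\pr^\alpha\log(r^4\rho)|+|\pr^\alpha\zeta|\lesssim r^{-|\alpha|}.
\end{equation}
\end{theorem}

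\begin{proof}[Proof of Theorem~\ref{main}]
{\bf Step 1: The solution near the singularity.}
Let $V^{in}$ be the function $V$ for the solution in Theorem~\ref{inner}. Choose a smooth function $\chi$ of $x/(c_1|u|^{1+\beta})$ which equals $0$ below $\frac12$ and $1$ above $\frac34$. We only consider $x\le x_1$, where $x_1<\frac12c_1u_1^{1+\beta}$ is small. Then $\chi V^{in}$ vanishes near $u=-u_1$. Extending it by zero, we obtain a flat function in the region
\[
\{u\le-b(x)\},\qquad b(x)=(x/c_1)^{\frac1{1+\beta}} .
\]
Define $f=\mathcal P(\chi V^{in})$ in this region and $f=0$ elsewhere. Then $f$ is supported where $\chi$ varies, and it is flat by Theorem~\ref{inner}~c).

Let $V$ be given by Theorem~\ref{outer}~a). Since $b'(x)\to\infty$ as $x\to0$, part b) of that theorem shows, after $x_0$ is decreased, that $V=\chi V^{in}$ for $u\le-b(x)$. It also shows that $V=0$ for $u\ge C_0x$. Thus $V$ agrees with $V^{in}$ in the part of $\mathcal I$ where $\chi=1$, and it solves \eqref{P} there and outside $\mathcal I$. The two solutions together define a smooth solution of \eqref{sys} in
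\[
\{u>-u_1,\ 0\le x\le x_0\}\setminus\{r=0,\ u\ge0\}.
\]
It has $M<1$, and $q<1$ near $u=0$, $r>0$, because $q_*<\frac12$ and $V$ is small. By \eqref{con}, $\mathcal C\to0$ as $r\to0$ for each fixed $u$. So we have a solution of \eqref{ee}, and part c) holds for it.

\medskip
{\bf Step 2: Regularity of the center for $u<0$.}
The two-dimensional metric and the fields $r,\rho,\xi$ are analytic across $r=0$, and they solve \eqref{ee} on both sides. Let $u^\dagger$ be constant along the ingoing null lines and equal to $u$ on $r=0$. In the coordinates $(u^\dagger,-r)$ the same solution again has the form \eqref{bondi}, with the same central values \eqref{center}. By uniqueness, the map which exchanges the two coordinate systems is an isometry. It fixes the line $r=0$, reverses the sign of $r$, and preserves $\rho$ and $\xi$.

In Fermi coordinates along this line the two-dimensional metric is $-N^2dt^2+d\varsigma^2$, and the isometry is $\varsigma\mapsto-\varsigma$. Hence $N,\rho,\xi^t$ are even in $\varsigma$, while $r,\xi^\varsigma$ are odd. Also $\pr_\varsigma r=1$ at $\varsigma=0$, since $M=0$ there. Therefore $g$, $\rho$ and $\xi$ are smooth in the Cartesian coordinates with radius $\varsigma$.

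\medskip
{\bf Step 3: The Cauchy data.}
Apply Theorem~\ref{far} with $r_0^\gamma=x_0$ and $3\tau<u_1$, and use the new solution for $r\ge r_0/4$. In the coordinates $(\bar u,r)$, a hypersurface $\Sigma=\{\bar u=-\Psi(r)\}$ is spacelike exactly when
\[
0<e^\omega(1-M)\Psi'<2 .
\]
Near the center let $\Sigma$ be the level set of the Fermi time $t$ through the point $u=-\tau$. Just outside the center we decrease $\Psi'$ to a positive value so small that $\Sigma$ stays in $\{u>-3\tau\}$ up to $r=2r_1$, with $\Psi(2r_1)<r_1$. We may assume that $e^\omega(1-M)$ is close to $1$ in the wedge. Beyond $2r_1$ we increase $\Psi'$ to $1$. Then $\Sigma$ stays in the wedge, and it is a smooth, complete, spacelike copy of $\R^3$. For large $r$ it is a level set of $\bar u+r$, so \eqref{symb} shows that the induced data are asymptotically flat.

Let $\mathcal M$ be the part of $\{u<0\}$ to the future of $\Sigma$. A past directed causal curve in $\mathcal M$ does not approach $u=0$. It cannot escape to $r=\infty$ without crossing $\Sigma$, because $g$ is close to the Minkowski metric for large $r$. So $\mathcal M$ is a future development of the data.

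\medskip
{\bf Step 4: Null infinity.}
The affine generator of the cones is $L=-\nabla u=e^{-\omega}\pr_r$. As $\omega$ is bounded for large $r$, the cones are complete. Along an ingoing radial null geodesic, with a dot for the affine derivative,
\[
\frac{dr}{du}=-\frac12e^\omega(1-M),\qquad
\frac d{du}\log(e^\omega\dot u)=\frac12\pr_r\big(e^\omega(1-M)\big).
\]
The normalization against $L$ means that $\dot u=1$ at $u=-\tau$. If the geodesic starts at large radius, then it stays in the strip and $\dot u$ remains comparable to $1$. It therefore reaches $u=0$ within an affine length $O(\tau)$.

Suppose that its endpoint $e$ belonged to a globally hyperbolic development containing $\mathcal M$. Let $o$ be the center of $\Sigma$. Each central point with $-\tau\le u<0$ is joined to the geodesic by an outgoing light ray, so it lies in the compact set $J^+(o)\cap J^-(e)$. This is impossible, since $|\mathrm{Ric}|^2=(1+3K^2)\rho^2$ is unbounded on these points. This proves b).

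\medskip
{\bf Step 5: The rate.}
By \eqref{center}, proper time at the center is $\lambda^{2k}du$. Hence
\[
s\sim(2k\beta)^{-1}|u|^{1+\beta}\lambda^{2k},\qquad |\log s|\sim2k|u|^{-\beta}.
\]
Since $\rho^k=\lambda^{-2k}$ and $1/k=1+1/K$, this gives \eqref{rate}. The rest of a) is Theorem~\ref{inner}~b).
\end{proof}

\section{The renormalization step}\label{sec:ren}

Here we prove Theorem~\ref{inner}. Near the core, time derivatives are small corrections to the static equation. As in \cite{KST} we treat them as source terms for an ordinary differential equation in $r$. Each such step costs one time derivative, and we pay for it by shrinking a disc of analyticity.

For $M<1$ we have $w=\sqrt{1-M+v^2}$ and $e^{-\zeta}=v+w$, so we may use $U=(\log\rho,v,M)$ as the unknown. For subsonic flows \eqref{sys} becomes
\begin{equation}\label{rad}
r\pr_rU=F(q,v,M)+re^{-\omega}B(v,M)\pr_uU,\qquad r\pr_r\omega=q\,\Omega(v,M),
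\end{equation}
with analytic $F$, $B$ and $\Omega$. Let $U_0(y)=(\log\rho_0,0,M_0)(y)$ be the star, and put $q_0=y^2\rho_0$. Let $\mathcal L(y)$ be the derivative of $U\mapsto F(y^2e^{U_1},U_2,U_3)$ at $U_0(y)$. We denote by $\Phi(y,y')$ the propagator of $y\pr_y-\mathcal L(y)$. The following facts are proved in Section~\ref{sec:star}.

\begin{lemma}\label{star}
The star exists for all $y\ge0$ and is holomorphic near a disc $|y|\le y_0\le\frac12$. For some $\sigma_0>0$ the following holds on the union of the half-line and the disc.

a) $q_0,M_0=O(|y|^2)$, the function $1-M_0$ stays away from zero, and
\[
|q_0-q_*|+|M_0-q_*|\lesssim\la y\ra^{-\sigma_0},\qquad
|\rho_0|\approx\la y\ra^{-2},\qquad |e^{\omega_0}|\approx\la y\ra^{2k}.
\]

b) The eigenvalues of $\mathcal L(0)$ are $0,-1,-2$. For $y'$ on the segment $(0,y]$,
\[
|\Phi(y,y')|\lesssim\big(\la y'\ra/\la y\ra\big)^{\sigma_0}.
\]

c) The equation $y\pr_yZ=\mathcal LZ$ has a solution with $Z=(1,0,0)+O(|y|^2)$ and $|Z|\lesssim\la y\ra^{-\sigma_0}$.
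\end{lemma}

After rescaling, the problem for the core has a small parameter $\eps$:
\begin{equation}\label{resc}
\begin{gathered}
y\pr_yU=F(q,v,M)+\eps ye^{-\omega}B(v,M)\pr_zU,\qquad y\pr_y\omega=q\,\Omega(v,M),\\
U(z,0)=(\theta(z),0,0),\qquad \omega(z,0)=-k\theta(z).
\end{gathered}
\end{equation}
Here $q=y^2\rho$. Fix $0<\sigma<\min(\sigma_0,\gamma)$. For $0<\eps\le\delta$ set
\begin{gather*}
X(y)=\delta^{-1}\eps\big((1+|y|)^\gamma-1\big),\\
\mathcal D=\{y\in\mathbb C:|y|\le y_0\}\cup\{y>0:X(y)\le\tfrac12\}.
\end{gather*}
Then $X\le\frac12$ on $\mathcal D$, and $\mathcal D$ contains all $y\ge0$ with $\eps y^\gamma\le\delta/2$.

\begin{proposition}\label{core}
Let $\delta$ be small and $0<\eps\le\delta$. Let $\theta$ be holomorphic for $|z|<2$, real for real $z$, with $\theta(0)=0$ and $|\theta|\le\delta$. Then \eqref{resc} has a solution $U=U_0+Y$, $\omega=\omega_0+\varpi$ for $|z|<\frac12$ and $y\in\mathcal D$. It is holomorphic in $z$, holomorphic in $y$ for $|y|<y_0$, and real and smooth for real arguments. It satisfies
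\begin{equation}\label{b1}
|Y|\lesssim\delta\la y\ra^{-\sigma},\qquad|\varpi|\lesssim\delta,
\end{equation}
and, for $|z|\le\frac14$,
\begin{equation}\label{b2}
|\rho^ke^\omega w-1|\lesssim\la y\ra^{-\sigma},\qquad |Y(0,y)|\lesssim\eps\la y\ra^\gamma .
\end{equation}
The implicit constants depend only on $K$ and $\sigma$.
\end{proposition}

\begin{proof}
{\bf Step 1: The spaces.}
For power series in $z$, write $f\prec h$ if each coefficient of $f$ is bounded in modulus by the corresponding coefficient of $h$. The function
\[
\varphi(z)=\frac1{16}\sum_{n\ge0}\frac{z^n}{(n+1)^2}
\]
satisfies $\varphi^2\prec\varphi$, and therefore $\varphi\varphi'\prec\varphi'$. Both relations persist when $z$ is replaced by $X+z$, with $0\le X\le\frac12$. Hence
\[
\|f\|_X=\inf\{C:\ f\prec C\varphi(X+z)\}
\]
is the norm of a Banach algebra in which $\|1\|_X\le16$. It decreases as $X$ increases, and it controls $\sup_{|z|<1/2}|f|$. Holomorphic functions act on small elements of this algebra through their Taylor series, with bounds independent of $X$. The Cauchy estimates give $\|\theta\|_0+\|\theta'\|_0\lesssim\delta$.

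Let $\mu(y)=\min(|y|,|y|^{-\sigma})$. We consider power series $W(z,y)$ in $z$ whose coefficients are continuous on $\mathcal D$, holomorphic for $|y|<y_0$ and real for real $y$. They form a Banach space with the norm
\[
\|W\|=\sup_{y\in\mathcal D\setminus\{0\}}\mu(y)^{-1}\|W(\cdot,y)\|_{X(y)} .
\]

\medskip
{\bf Step 2: The radial integration.}
Define, integrating along segments,
\[
(\mathcal Kf)(z,y)=\int_0^y\Phi(y,y')f(z,y')\,\frac{dy'}{y'},\qquad \Gamma(y)=ye^{-\omega_0(y)} .
\]
Since $\sigma<\sigma_0$, Lemma~\ref{star}~b) gives
\[
|\Phi(y,y')|\,\mu(y')\lesssim\mu(y),\qquad
\int_0^y|\Phi(y,y')|\,\mu(y')\,\Big|\frac{dy'}{y'}\Big|\lesssim\mu(y).
\]
The second bound and the monotonicity of $X$ imply
\begin{equation}\label{K1}
\|\mathcal Kf\|\lesssim\|f\|.
\end{equation}
Next, $|\Gamma(y)|\lesssim|y|(1+|y|)^{\gamma-1}$, so on $\mathcal D$ we have
\begin{equation}\label{Gam}
\eps|\Gamma(y)|\lesssim\delta\,|y|\,X'(|y|),\qquad \eps|\Gamma(y)|\lesssim\delta\min(|y|,1).
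\end{equation}
If $\|h(\cdot,y)\|_{X(y)}\le1$, then $h\,\pr_zW\prec\|W\|\,\mu(y)\,\varphi'(X(y)+z)$. Moreover,
\[
\int_0^{|y|}X'(y')\,\varphi'(X(y')+z)\,dy'\prec\varphi(X(y)+z).
\]
Combining these with the first bound for $\Phi$, we recover the lost derivative:
\begin{equation}\label{K2}
\|\mathcal K(\eps\Gamma h\,\pr_zW)\|\lesssim\delta\,\|W\|\,\sup_y\|h(\cdot,y)\|_{X(y)} .
\end{equation}

\medskip
{\bf Step 3: The fixed point.}
We look for $Y=\theta Z+W$ with $\|W\|\le\delta$. Then
\begin{equation}\label{Y}
\|Y\|_{X(y)}\lesssim\delta\la y\ra^{-\sigma},\qquad\|(Y_2,Y_3)\|_{X(y)}\lesssim\delta\mu(y).
\end{equation}
The equation for $\omega$ is solved by
\[
\varpi=-k\theta+\int_0^y\big[q_0e^{Y_1}\Omega(Y_2,M_0+Y_3)-q_0\,\Omega(0,M_0)\big]\frac{dy'}{y'} .
\]
The bracket has norm $O(|q_0|\,\|Y\|_{X})=O(\delta\mu)$. Hence $\|\varpi\|_{X(y)}\lesssim\delta$, and $\varpi$ depends on $W$ in a Lipschitz manner. It follows that
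\[
h=e^{-\varpi}B(Y_2,M_0+Y_3)
\]
is bounded and Lipschitz in $W$, for the norm $\sup_y\|\cdot\|_{X(y)}$.

Let $\mathcal Q(Y)$ be the part of $F(q_0e^{Y_1},Y_2,M_0+Y_3)$ of degree at least two in $Y$. Every term which contains $Y_1$ carries a factor $q_0$. So by \eqref{Y},
\begin{equation}\label{Q}
\|\mathcal Q(Y)-\mathcal Q(\tilde Y)\|_{X(y)}\lesssim\delta\mu(y)\,\|Y-\tilde Y\|_{X(y)} .
\end{equation}
The equation for $U$ is now solved by a fixed point of
\begin{equation}\label{fix}
W\mapsto\mathcal K\big(\mathcal Q(Y)+\eps\Gamma h\,\theta'Z\big)+\mathcal K(\eps\Gamma h\,\pr_zW).
\end{equation}
For the first term we use \eqref{K1}, \eqref{Q} and the second bound in \eqref{Gam}. For the second term we use \eqref{K2}. On the ball $\|W\|\le\delta$ the map has size $O(\delta^2)$ and Lipschitz constant $O(\delta)$. It therefore has a fixed point, which satisfies \eqref{b1}. Smoothness for $y>0$ follows from the equation.

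\medskip
{\bf Step 4: The bounds \eqref{b2}.}
The second equation in \eqref{sys} now reads
\[
\pr_y(\rho^ke^\omega w)=\eps\,\pr_z(\rho^ke^\zeta),
\]
and $\rho^ke^\omega w=1$ at $y=0$. By \eqref{b1} and the Cauchy estimates, the right side is $O(\eps\la y\ra^{-2k-\sigma})$ for $|z|\le\frac14$. Since $\sigma<\gamma=1-2k$, its integral is $O(\eps\la y\ra^{\gamma-\sigma})$. This proves the first bound, because $\eps\la y\ra^\gamma\lesssim1$ on $\mathcal D$.

At $z=0$ we have $Y=W$, $|\mathcal Q(Y)|\lesssim\mu|Y|$ and $|\pr_zY|\lesssim1$. Thus \eqref{fix} gives
\[
|Y(0,y)|\lesssim\int_0^y\big(\mu\,|Y(0,y')|+\eps|\Gamma|\big)\Big|\frac{dy'}{y'}\Big| .
\]
The second bound follows from Gronwall's inequality, since $\int_0^\infty\mu\,dy/y<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inner}]
Fix $\delta$ as above. Given $u_0\in(-1,0)$, set $\lambda_0=\lambda(u_0)$ and $T=\delta_1|u_0|^{1+\beta}$. The substitution
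\[
u=u_0+Tz,\qquad r=\lambda_0y,\qquad \rho\to\lambda_0^{-2}\rho,\qquad e^\omega\to\lambda_0^{2k}e^\omega
\]
turns \eqref{rad} and \eqref{center} into \eqref{resc}, with
\[
\eps=\lambda_0^\gamma/T,\qquad\theta(z)=2(|u_0|-Tz)^{-\beta}-2|u_0|^{-\beta}.
\]
If $\delta_1$ is small in terms of $\delta$ and $\beta$, then $|\theta|\le\delta$ for $|z|<2$. Also $\eps\to0$ as $u_0\to0$. So for $|u_0|<u_1$, with $u_1$ small, Proposition~\ref{core} yields a subsonic solution with $M<1$ in the rectangle
\[
|u-u_0|<T/4,\qquad 0\le x\le\delta T/2 .
\]

We check that these solutions agree on overlaps. Expand an analytic solution of \eqref{rad} and \eqref{center} in powers of $r$, with coefficients $U^{(n)}(u)$ and $\omega^{(n)}(u)$. For $n\ge1$, the equations express $(n-\mathcal L(0))U^{(n)}$ and $n\omega^{(n)}$ in terms of lower coefficients and their derivatives. By Lemma~\ref{star}~b) all coefficients are determined. This is the uniqueness in a), and it shows that two of our solutions agree for small $r$. Suppose that they agree up to some $r>0$, on their common interval of $u$. By local uniqueness for the hyperbolic evolution in $r$, they agree up to a larger radius on a smaller interval. By analyticity in $u$, they then agree on the whole interval. Hence they agree wherever both are defined.

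We obtain a solution in $\mathcal I$ with $c_1=\delta\delta_1/4$. Part b) is the second bound in \eqref{b2}. For part c), let $x\approx T$, so that $y^\gamma\approx1/\eps$. By Lemma~\ref{star}~a), \eqref{b1} and \eqref{b2}, the quantities
\[
\log(q/q_*),\qquad v,\qquad M-q_*,\qquad \rho^ke^\omega w-1
\]
are $O(\eps^{\sigma/\gamma})$ on the complex disc $|z|\le\frac14$. So is $V$, which is an analytic function of them and vanishes with them. Now $\eps=O(|u_0|^N)$ for every $N$. Each $u$ derivative costs a factor $T^{-1}$ by the Cauchy estimates, and $x$ derivatives are computed from \eqref{P}. These losses are powers of $|u_0|$, and c) follows.
\end{proof}

\section{The static star and the linearized radial equation}\label{sec:star}

This section contains the proof of Lemma~\ref{star}. The convergence of the star to \eqref{tolman} is well known, see for instance \cite{HRU}. We include a short argument.

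Write $D=y\pr_y$. For time independent solutions with $v=0$, the system \eqref{sys} reduces to $\rho^ke^\omega\sqrt{1-M}=\mathrm{const}$ and
\begin{equation}\label{tov}
DM=q-M,\qquad D\log\rho=-\frac{M+Kq}{2k(1-M)} .
\end{equation}
As a system for $(\log\rho,M)$, this has a regular singular point at $y=0$ with exponents $0$ and $-1$. It therefore has a convergent even power series solution with $\rho_0(0)=1$ and $M_0=\frac13y^2+O(y^4)$.

For $y>0$ we use the autonomous form
\[
DM=(q-q_*)-(M-q_*),\qquad
D\log q=-\frac{\alpha(M-q_*)+\frac{1+K}2(q-q_*)}{1-M},
\]
where $\alpha=2+\frac1{2k}$. The function
\[
E=q-q_*\log q+\alpha\int_{q_*}^M\frac{m-q_*}{1-m}\,dm
\]
has compact sublevel sets in $\{q>0,\ M<1\}$, and
\[
DE=-\frac{\frac{1+K}2(q-q_*)^2+\alpha(M-q_*)^2}{1-M}.
\]
Hence the solution is global and converges to $(q_*,q_*)$. In the variables $(\log q,M)$, the linearization at this point is
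\begin{equation}\label{hur}
\begin{pmatrix}-\frac{(1+K)q_*}{2(1-q_*)}&-\frac\alpha{1-q_*}\\[3pt] q_*&-1\end{pmatrix}.
\end{equation}
Its trace is negative and its determinant is positive. So the convergence is exponential in $\log y$, which proves a).

For b), the first equation in \eqref{sys} without its time derivative reads
\[
Dv=-\big(2+D\omega+(1-k)D\log\rho\big)v .
\]
Thus $\mathcal L(y)$ is block triangular. One block is the linearization of \eqref{tov}, and the other is the scalar $-(2+D\omega_0+(1-k)D\log\rho_0)$.

Near $y=0$ we have $\mathcal L(y)=\mathcal L(0)+O(|y|^2)$. The first block of $\mathcal L(0)$ has the eigenvalues $0$ and $-1$, and the second equals $-2$. Hence $e^{t\mathcal L(0)}$ is bounded for $t\ge0$, and by Gronwall's inequality $\Phi$ is bounded as long as $y$ is bounded.

As $y\to\infty$, the first block tends to \eqref{hur}. The second tends to $-4k$, since $D\omega_0\to2k$ and $D\log\rho_0\to-2$. So $\mathcal L(y)$ converges to a matrix whose eigenvalues have negative real parts. This gives the decay of $\Phi$, after $\sigma_0$ is decreased if necessary.

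Finally, differentiating the family of rescaled stars with respect to the logarithm of the central density gives the solution
\[
Z=\tfrac12\big(D\log q_0,\ 0,\ DM_0\big).
\]
It satisfies c) by a) and \eqref{tov}. \qed

\section{The radial transport equations}\label{sec:trans}

We now prove Theorem~\ref{outer}. Here and in the next section we use the standard local theory for diagonal quasilinear systems in one space dimension, which rests on integration along characteristics; see \cite[Chapter~V]{CH}. Smooth data with bounded derivatives have a unique local smooth solution, propagation has finite speed, and the life span is controlled by the $C^1$ norm.

Assume that $x_1\le1$. Take $x^{(n)}\to0$, and let $V_n$ solve $\mathcal PV_n=f$ with $V_n=0$ at $x=x^{(n)}$. Write $\|\cdot\|_m$ for the $C^m$ norm in $u\in\R$. Suppose that $\|V_n\|_1\le\delta_0$ on $[x^{(n)},x]$. We differentiate the equation up to $m$ times in $u$ and integrate each component along its characteristic. By interpolation, the commutators with $\mathcal A(V_n)\pr_u$ are bounded by $C_m\|V_n\|_m$. The same bound holds for the derivatives of $G(V_n)$, since $G(0)=0$. Thus
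\[
\|V_n(x)\|_m\le\int_{x^{(n)}}^x\Big(\frac{C_m}{x'}\|V_n(x')\|_m+\|f(x')\|_m\Big)dx' .
\]
By Gronwall's inequality and the flatness of $f$, for every $N$,
\begin{equation}\label{flat}
\|V_n(x)\|_m\le\int_0^x\Big(\frac x{x'}\Big)^{C_m}\|f(x')\|_m\,dx'\le C_{m,N}\,x^N .
\end{equation}
With $m=1$ this improves the assumed bound on an interval $x\le x_0$ which does not depend on $n$. So $V_n$ exists up to $x_0$ and satisfies \eqref{flat} for all $m$. The equation then bounds all $x$ derivatives locally uniformly. A subsequence converges to a flat solution, which proves a).

For b), note that $b'\ge C_0$. Hence a characteristic which is followed towards smaller $x$ stays in the given region. The difference of two solutions satisfies
\[
\big|(\pr_x+\mathcal A(V)\pr_u)(V-\tilde V)\big|\le Cx^{-1}|V-\tilde V| .
\]
Let $d(x)$ be the supremum of $|V-\tilde V|$ over the section of the region at $x$. Then $d(x)\le(x/x')^Cd(x')$ for $x'<x$. The right side tends to zero with $x'$, by flatness. \qed

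\section{The asymptotically flat extension}\label{sec:far}

It remains to prove Theorem~\ref{far}. We now evolve in $u$, with the unknowns
\[
S_\pm=\zeta\pm\kappa P,\qquad P=\log(r^4\rho).
\]
Then $q=r^{-2}e^P$. With $\ell=\log r$, the equations \eqref{char} become
\begin{equation}\label{S}
\pr_uS_\pm+r^{-1}e^\omega\big(\Lambda_\pm\pr_\ell S_\pm-\tilde H_\pm\big)=0,\qquad
\tilde H_\pm=H_\pm\pm4\kappa\Lambda_\pm .
\end{equation}
The last two equations in \eqref{sys} are equivalent to
\begin{equation}\label{quad}
\pr_r\omega=\frac{1+K}{2r}\,q\,e^{2\zeta},\qquad
\pr_r\big(r(1-M)e^\omega\big)=e^\omega\Big(1-\frac{1-K}2\,q\Big),
\end{equation}
so they are solved by quadratures. Let $C^m_\ell$ denote the space of functions with $m$ bounded derivatives in $\ell$. Since $q=O(r^{-2})$ when $P$ is bounded, the resulting map $(P,\zeta)\mapsto(\omega,M)$ is bounded and Lipschitz on bounded subsets of $C^m_\ell$, for each $m\ge0$. Hence the usual iteration for diagonal systems, which is bounded in $C^m_\ell$ and contracts in $C^0_\ell$, applies to \eqref{S} and \eqref{quad}.

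\medskip
{\bf Step 1: The strip.}
On the cone $u=-\tau$ we prescribe $(P,\zeta)$ for $r\ge r_0/8$. For $r\le r_0/2$ they are those of the given solution, and for $r\ge r_0$ they are fixed constants. In between we interpolate with a fixed cutoff. If the constant value of $P$ is sufficiently negative, then $q<1$ everywhere. These data are bounded in each $C^m_\ell$, uniformly for small $\tau$.

We integrate \eqref{quad} from $r=r_0/4$, where $\omega$ and $M$ are taken from the given solution. To avoid a boundary condition, we multiply the second term in \eqref{S} by a cutoff which vanishes near $r_0/8$ and equals $1$ for $r\ge3r_0/16$. This problem has a smooth solution for $|u+\tau|\le\tau_0$, where $\tau_0$ is independent of $\tau$. All derivatives of $P$ and $\zeta$ in $(u,\ell)$ are bounded, and we may assume that $q<2$.

Consider a trapezoid centered at $r=r_0/4$, with base on $u=-\tau$, whose sides move inward faster than the characteristics. In it, the integrals in \eqref{quad} involve only points of the trapezoid. So if $\tau_0$ is small, then our solution equals the given one near $r=r_0/4$ for $|u+\tau|\le\tau_0$. We take $\tau\le\tau_0/2$ and keep the part $r\ge r_0/4$. Since $\mathcal C=0$ at $r=r_0/4$, this is a solution of \eqref{ee}. The second equation in \eqref{quad} and $q<2$ give $M<1$. The stated bounds on $\omega$ and $M$ follow from \eqref{quad} and \eqref{sys}.

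\medskip
{\bf Step 2: The normalization at infinity.}
The limit $\omega_\infty(u)=\lim_{r\to\infty}\omega$ exists and is smooth. Define $\bar u$ by $d\bar u=e^{\omega_\infty}du$ and $\bar u(-\tau)=0$. This change leaves $\rho$, $\zeta$ and $M$ unchanged and replaces $\omega$ by $\omega-\omega_\infty$. From now on we use $\bar u$ as the retarded time.

By \eqref{sys} the limit $m_\infty=\lim_{r\to\infty}rM$ exists. It does not depend on $\bar u$, because $\mathcal C=0$ gives $\pr_{\bar u}(rM)=O(r^{-2})$. Therefore
\begin{equation}\label{inf}
\begin{aligned}
\omega&=-\frac{1+K}2\int_r^\infty q\,e^{2\zeta}\,\frac{dr'}{r'},\\
r(1-M)e^\omega&=r-m_\infty+\int_r^\infty\Big(1-e^\omega+\frac{1-K}2\,q\,e^\omega\Big)dr' .
\end{aligned}
\end{equation}

\medskip
{\bf Step 3: The wedge.}
In the coordinates $a=\bar u/r$ and $\ell$, the equations \eqref{S} read
\begin{equation}\label{wedge}
(1-ae^\omega\Lambda_\pm)\,\pr_aS_\pm+e^\omega\Lambda_\pm\,\pr_\ell S_\pm=e^\omega\tilde H_\pm .
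\end{equation}
We solve them from $a=0$ down to $a=-\frac32$, for all $\ell\in\R$. As data we take the constant values of $S_\pm$ chosen in Step 1.

First set $q=M=\omega=0$ in the coefficients. The solution is then independent of $\ell$ and satisfies
\[
\pr_aS_\pm=\frac{\tilde H_\pm}{1+|a|\Lambda_\pm}.
\]
By \eqref{LH}, the numerator is an affine function of $e^{-2\zeta}$. The denominator is at least
\[
\frac14+\frac{|a|}2\,\frac{1-c}{1+c}\,e^{-2\zeta}.
\]
So the right side is bounded, uniformly in $S_\pm$, once $a$ is away from $0$. The solution $S^0_\pm(a)$ therefore exists on all of $[-\frac32,0]$.

Now define $q=e^{P-2\ell}$, and define $\omega$ and $M$ by \eqref{inf}. Before inserting these three functions into \eqref{wedge}, multiply them by a cutoff which vanishes for $\ell\le\ell_1$ and equals $1$ for $\ell\ge\ell_1+1$. The integrals in \eqref{inf} run along the curves $t\mapsto(ae^{-t},\ell+t)$, $t\ge0$. They involve only values of $a$ closer to $0$, and they commute with translations in $\ell$ apart from explicit exponential factors. Hence the local theory applies as before. As long as $S_\pm-S^0_\pm$ is at most $1$ in $C^1_\ell$, the three functions are $O(e^{-\ell_1})$ in $C^1_\ell$. Integration along characteristics and Gronwall's inequality then give
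\[
\|S_\pm(a)-S^0_\pm(a)\|_{C^1_\ell}\lesssim e^{-\ell_1}.
\]
So for large $\ell_1$ the solution exists on $[-\frac32,0]\times\R$, and all its derivatives in $(a,\ell)$ are bounded. Together with \eqref{inf} this proves \eqref{symb}.

For $\ell\ge\ell_1+1$ we have a solution of \eqref{sys}. By \eqref{symb}, $\mathcal C\to0$ as $r\to\infty$, so it solves \eqref{ee}. Finally, this solution and the one from Step 1 both satisfy \eqref{S} and \eqref{inf} for large $r$, with the same data on $\bar u=0$. The integrals in \eqref{inf} involve only larger radii. By uniqueness in a region $\{r\ge r_2+C|\bar u|\}$, with $r_2$ and $C$ large, the two solutions agree on their overlap for $r\ge r_1$, if $r_1$ is large enough. This completes the proof of Theorem~\ref{far}. \qed

\end{document}
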